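\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}

\makeatletter
\def\@seccntformat#1{\csname the#1\endcsname.\ }
\def\@biblabel#1{#1.}
\makeatother

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corol}{Corollary}
\newenvironment{proof}{\par\addvspace{1mm}{\it Proof.} }%
{\quad$\blacktriangle$\par\addvspace{1mm}}

\title{On the number of mutually orthogonal latin squares\\ and the length of MDS codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every sufficiently large $n$ there exist at least
$n^{1/4}/\ln^3 n$ mutually orthogonal latin squares of order $n$.
Equivalently, MDS codes of dimension $2$ and of this length exist over
every large alphabet. The best exponent known before was $1/14.3$. For
almost all $n$ we obtain the exponent $1/3$. The proofs rest on a new
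direct construction, which also gives $p-1$ mutually orthogonal latin
squares of order $p(p+1)$ for every odd prime $p$.
\end{abstract}

MSC 05B15, 94B25, 11P32

\section{Introduction}

Let $X_1,\dots,X_k$ be alphabets of cardinality $n$. A set of words
$C\subset X_1\times\dots\times X_k$ is a {\it transversal design}
$TD(k,n)$ if for all $i\ne j$ each pair from $X_i\times X_j$ occurs in
exactly one word. Such a set is an {\it MDS code} of order $n$, length
$k$ and code distance $k-1$. It is equivalent to a system of $k-2$
{\it mutually orthogonal latin squares} (MOLS) of order $n$. Denote by
$N(n)$ the largest number of MOLS of order $n$.

Potapov \cite{Potapov} proved that, for a fixed number of squares, the
logarithm of the number of systems of MOLS of order $n$ is
$\Theta(n^2\ln n)$. The asymptotics of this logarithm now follow from
the results of Keevash \cite{Keevash} and Luria \cite{Luria}. When the
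number of squares grows with $n$, the basic question is whether there
is even one system. It is known that $N(n)\le n-1$, with equality for
prime powers. The product construction of MacNeish \cite{MacNeish}
gives nothing for $n\equiv2\pmod 4$, and Euler's conjecture for these
orders was disproved only by Bose, Shrikhande and Parker \cite{BSP}.

Chowla, Erd\H os and Straus \cite{CES} showed that $N(n)\gg n^{1/91}$.
The exponent was raised to about $1/42$ by Rogers \cite{Rogers}, to
$1/26$ by Wang \cite{Wang}, to $1/17$ by Wilson \cite{Wilson}, to
$1/14.8$ by Beth \cite{Beth} and to $1/14.3$ by Lu \cite{Lu}. We know
of no later improvement. All these bounds apply sieve methods to
recursive constructions which start from finite fields. Erd\H os
\cite{Erdos} asked whether $N(n)\gg n^{1/2}$.

In this paper we prove that
\[
N(n)\ge \frac{n^{1/4}}{\ln^3 n}\quad\mbox{for all large $n$},\qquad
N(n)\ge \frac{n^{1/3}}{\ln^3 n}\quad\mbox{for almost all $n$}
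\]
(Theorems \ref{thall} and \ref{thae}). We also prove that
$N(p^2+p)\ge p-1$ for every odd prime $p$ (Corollary \ref{corp}). Thus
$N(n)>\sqrt n-2$ for infinitely many $n\equiv2\pmod4$. For example,
$N(132)\ge10$ and $N(182)\ge12$, while the table in \cite{HCD} gives
$6$ in both cases. For general $n$ the question of Erd\H os remains
open.

The main idea of the direct construction is the following. To adjoin
new symbols to a design over a group, one usually looks for an array
with empty cells in which the {\it differences} of any two rows run
over the group (a quasi-difference matrix, see \cite{HCD,WilsonFew}).
If differences are replaced by {\it sums}, then such an array can be
written down at once. Sums are converted into a design by means of a
parabola, since the slope of a chord of $y=x^2$ is the sum of the
abscissae of its ends. This can be done in two ways. They adjoin to
$p^2$ symbols a multiple of $p$ or a multiple of $p-1$ new symbols, and
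the length of the code can be as large as $p-2$.

The main idea of the proof of the lower bounds is to apply the
weighting construction of Wilson \cite{Wilson} and Brouwer and van Rees
\cite{BvR} twice. The first application gives designs of length $k$ and
of orders $s^2t+u$ and $s^2(t-1)+u$, where $s,t,u$ are primes of sizes
about $k$, $k$ and $k^2$. Almost all integers of size about $k^3$ have
one of these forms. In the second application these designs are the
ingredients, and no primality condition on the remainder is needed.
This gives all orders of size about $k^4$.

\section{MDS codes with holes}

Suppose that each alphabet $X_i$, $|X_i|=n$, contains disjoint subsets
$H_i^1,\dots,H_i^r$, where $|H_i^a|=h_a$. A set of words is a
$TD(k,n;h_1,\dots,h_r)$ if for all $i\ne j$ the pairs from the sets
$H_i^a\times H_j^a$ occur in no word, and every other pair from
$X_i\times X_j$ occurs in exactly one word. The family
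$(H^a_1,\dots,H^a_k)$ is called a {\it hole} of order $h_a$. Holes of
order $0$ are ignored. If we put a $TD(k,h_a)$ on a hole, then the hole
disappears. If we put a $TD(k,h_a;w)$ on it, then it shrinks to order
$w$.

The following proposition is well known.

\begin{proposition}\label{profield}
If $q$ is a prime power and $k\le q+1$, then there is a $TD(k,q)$. If
$s\ge k$ is a prime and $w\in\{0,1,s,s^2\}$, then there is a
$TD(k,s^2;w)$.
\end{proposition}

For the second statement one evaluates the polynomials $\lambda x+\mu$
over $GF(s^2)$ at $k$ points of $GF(s)$. Then one deletes no word, one
word, the words with $\lambda,\mu\in GF(s)$, or all words.

Next we state the construction of \cite{Wilson,BvR} in the form that we
need; see \cite{CDW} for other choices of the set $E$. Let $t\ge k$ be
a prime and let $a_1,\dots,a_k\in GF(t)$ be distinct. Let $E$ be a set
of points $e=(\beta,\gamma)\in GF(t)^2$ with
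$\beta\notin\{a_1,\dots,a_k\}$. Each $e\in E$ has a positive integer
weight $w(e)$, and $v$ is the total weight. A {\it line} is a function
$g(x)=\lambda x+\mu$ over $GF(t)$. It passes through $(\beta,\gamma)$
if $g(\beta)=\gamma$. Fix an integer $M\ge1$. If $e_1,\dots,e_r$ are
all the points of $E$ on $g$, then an {\it ingredient} for $g$ is a
\[
TD\bigl(k,\ M+w(e_1)+\dots+w(e_r);\ w(e_1),\dots,w(e_r)\bigr).
\]

\begin{proposition}\label{proW}
\noindent{\rm (a)} Suppose that every line has an ingredient. Then there
is a design of order $Mt+v$ with one hole for each abscissa $\beta$.
The order of this hole is the total weight of the points of $E$ with
abscissa $\beta$.

\noindent{\rm (b)} Suppose that $E$ lies on the line $g=0$ and every
other line has an ingredient. Then there is a $TD(k,Mt+v;M+v)$.

In both cases, if the constant lines $g=1$ and $g=2$ miss $E$, then one
can obtain two additional holes of order $M$.
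\end{proposition}
\begin{proof}
Take disjoint sets $U_e$ of new symbols with $|U_e|=w(e)$, and a set
$O$ with $|O|=M$. Each alphabet consists of $GF(t)\times O$ and all the
sets $U_e$. Put the ingredient for $g$ on the alphabets
\[
(\{g(a_i)\}\times O)\cup\bigcup_{e\in g}U_e,\qquad i=1,\dots,k,
\]
with holes $U_e$, and take the union of the ingredients.

Assign the point $(a_i,y)$ to a symbol $(y,o)$ in position $i$, and the
point $e$ to a symbol from $U_e$. Consider two symbols in different
positions. If their points have different abscissae, then exactly one
line passes through both points, and the pair occurs exactly once. If
the abscissae are equal, then both symbols are new and the pair does
not occur. This proves (a).

In case (b) the points of $E$ have different abscissae, and we omit the
line $g=0$. The missing pairs are then exactly the pairs from
$(\{0\}\times O)\cup\bigcup_eU_e$. For the last statement we also omit
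the lines $g=1$ and $g=2$.
\end{proof}

\section{Direct constructions}

In this section $p$ is an odd prime, $F=GF(p)$, and
$\infty_1,\dots,\infty_h$ are additional symbols, which we call
infinite.

\begin{proposition}\label{prosum}
Let $k\ge3$, $h\ge0$ and $h(k-2)\le p$. There is a set $B$ of vectors
of length $k$ over $F\cup\{\infty_1,\dots,\infty_h\}$ with the
following properties.

\noindent{\rm (a)} Each vector has at most one infinite entry. For all
$i$ and $r$ exactly one vector has $\infty_r$ in position $i$.

\noindent{\rm (b)} For all $i\ne j$ and $c\in F$ exactly one $b\in B$
has finite $b_i,b_j$ with $b_i+b_j=c$.

\noindent{\rm (c)} If $k\le p-2$, then for each $b\in B$ the elements
$b_i+i$ with finite $b_i$ are distinct.
\end{proposition}
\begin{proof}
For $1\le r\le h$ and $1\le l\le k$ include in $B$ the vector
\begin{equation}\label{eqb}
b_i=\begin{cases}
(r-1)(k-2)+l-2, & i<l,\\
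\infty_r, & i=l,\\
(r-1)(k-2)+l, & i>l.
\end{cases}
\end{equation}
Include also the constant vectors $(c,\dots,c)$ for $h(k-2)<c\le p$.
All integers are read modulo $p$. Property (a) is clear.

Let $i<j$ and $l\notin\{i,j\}$. For the vector (\ref{eqb}) we have
$b_i+b_j=2\bigl((r-1)(k-2)+l'\bigr)$, where $l'=l$ if $l<i$, $l'=l-1$
if $i<l<j$, and $l'=l-2$ if $l>j$. The number $l'$ is the rank of $l$
in $\{1,\dots,k\}\setminus\{i,j\}$, so it runs over $1,\dots,k-2$.
Hence the vectors (\ref{eqb}) give the sums $2c$ with $1\le c\le
h(k-2)$. The constant vectors give the sums $2c$ with $h(k-2)<c\le p$.
This proves (b).

For each $b\in B$ the integers $b_i+i$ increase strictly with $i$, and
any two of them differ by at most $k+1$. This proves (c).
\end{proof}

For example, let $p=5$, $k=6$ and $h=1$. The vectors of $B$ are the
columns of the array below. The rows in boldface have the sums
$2,4,1,3,0$.
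\[
\begin{array}{|c|c|c|c|c|c|c|}
\hline \infty&0&1&2&3&4&0\\
\hline {\bf 1}&\infty&{\bf 1}&{\bf 2}&3&{\bf 4}&{\bf 0}\\
\hline 1&2&\infty&2&3&4&0\\
\hline 1&2&3&\infty&3&4&0\\
\hline {\bf 1}&2&{\bf 3}&{\bf 4}&\infty&{\bf 4}&{\bf 0}\\
\hline 1&2&3&4&0&\infty&0\\
\hline
\end{array}
\]

\begin{theorem}\label{thdir}
Let $p$ be an odd prime, $k\ge3$, $h\ge0$ and $h(k-2)\le p$.

\noindent{\rm (a)} If $k\le p+1$, then there is a $TD(k,p^2+hp;\,hp)$.

\noindent{\rm (b)} If $k\le p-2$, then there is a
$TD(k,p^2+h(p-1);\,h(p-1))$.
\end{theorem}
\begin{proof}
Take the set $B$ from Proposition \ref{prosum}.

(a) Choose distinct $a_1,\dots,a_k\in F\cup\{\omega\}$, where $\omega$
is the point at infinity. For a polynomial $f=\lambda x^2+\mu x+\nu$
over $F$ let $f'$ be its derivative, and put $f(\omega)=\lambda$,
$f'(\omega)=-\mu$. For distinct $a,a'\in F$ we have
\[
f'(a)+f'(a')=2\,\frac{f(a)-f(a')}{a-a'},\qquad
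f'(a)+f'(\omega)=2af(\omega).
\]
So for $i\ne j$ there is a function $\sigma_{ij}$, independent of $f$,
such that
\begin{equation}\label{eqsig}
f'(a_i)+f'(a_j)=\sigma_{ij}\bigl(f(a_i),f(a_j)\bigr).
\end{equation}
Moreover, the map $f\mapsto(f(a_i),f'(a_i),f(a_j))$ is a bijection from
the polynomials of degree at most $2$ onto $F^3$.

The alphabet is $F\times(F\cup\{\infty_1,\dots,\infty_h\})$, and the
hole consists of the symbols with infinite second component. For each
such $f$ and each $b\in B$ take the word whose $i$th symbol is
\[
\bigl(f(a_i),\ f'(a_i)+b_i\bigr),
\]
where $y+\infty_r=\infty_r$. Consider a symbol $(x,y)$ in position $i$
and a symbol $(x',y')$ in position $j$.

Let $y$ and $y'$ be finite. By (\ref{eqsig}), a word containing this
pair must have $b_i+b_j=y+y'-\sigma_{ij}(x,x')$. This determines $b$.
The conditions
\begin{equation}\label{eqf}
f(a_i)=x,\qquad f'(a_i)=y-b_i,\qquad f(a_j)=x'
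\end{equation}
then determine $f$. For these $b$ and $f$ the identity (\ref{eqsig})
gives $f'(a_j)+b_j=y'$. So the pair occurs exactly once.

Let $y$ be finite and $y'=\infty_r$. Then $b$ is the unique vector with
$b_j=\infty_r$. Its entry $b_i$ is finite, and $f$ is again determined
by (\ref{eqf}). Finally, no word contains two symbols from the hole.

(b) The alphabet consists of $F^2$ and the hole
$F^*\times\{\infty_1,\dots,\infty_h\}$. We take words of two kinds. For
$z\in F^2$, $\lambda\in F^*$ and $b\in B$ the $i$th symbol of a word of
the first kind is
\[
z+\lambda(d_i,d_i^2)\ \mbox{ with } d_i=b_i+i\quad\mbox{if $b_i$ is finite},
\qquad (\lambda,\infty_r)\quad\mbox{if } b_i=\infty_r .
\]
For $z\in F^2$ and $\mu\in F$ the $i$th symbol of a word of the second
kind is $z+(0,\mu i)$.

Consider two symbols from $F^2$ in positions $i$ and $j$, and let
$(\xi,\eta)$ be their difference. In a word of the first kind the
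difference equals $\lambda(d_i-d_j)(1,d_i+d_j)$, and $d_i\ne d_j$ by
Proposition \ref{prosum}(c). So if $\xi=0$, then the pair occurs only
in a word of the second kind, and it determines $\mu$ and $z$. If
$\xi\ne0$, then the pair occurs only in a word of the first kind. In
this case the equation $b_i+b_j=\eta/\xi-i-j$ determines $b$, after
which $\lambda$ and $z$ are found uniquely.

A symbol $(\lambda,\infty_r)$ in position $j$ determines $\lambda$ and
$b$, and then a symbol from $F^2$ in position $i$ determines $z$. No
word contains two symbols from the hole.
\end{proof}

Take $k=p+1$ and $h=1$ in Theorem \ref{thdir}(a), and fill the hole
with a $TD(p+1,p)$. We obtain:

\begin{corol}\label{corp}
For every odd prime $p$ there exist $p-1$ MOLS of order $p(p+1)$.
\end{corol}

\section{Recursive constructions}

Fix $k\ge3$ and a prime $s\ge k+2$. An integer $m$ is called {\it
$s$-good} if there is a $TD(k,m;s^2,s^2)$. By Proposition
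\ref{profield}, in this case there is a $TD(k,m;w,w')$ for all
$w,w'\in\{0,1,s,s^2\}$. In particular, there is a $TD(k,m)$.

\begin{proposition}\label{proin}
Let $t$ and $u$ be primes with $2s^2\le u\le s^2t/(8k)$, and let
$\delta\in\{0,1\}$. Then the number $s^2(t-\delta)+u$ is $s$-good.
\end{proposition}
\begin{proof}
The hypothesis implies $t\ge16k$. Put $v=u-\delta s^2$. Since $v\ge
s^2$, we can write $v=xs+y(s-1)$ with integers $x,y\ge0$. Let
$h_0=\lfloor s/k\rfloor\ge s/(2k)$. Split $v$ into weights of the forms
$hs$ and $h(s-1)$ with $1\le h\le h_0$. The number of weights needed is
at most
\[
\frac{v}{(s-1)h_0}+2\le\frac{st}{4(s-1)}+2\le t-k.
\]
We apply Proposition \ref{proW} with $M=s^2$. By Theorem \ref{thdir},
every line through at most one weighted point has an ingredient.

If $\delta=0$, then we place the weights at points with a common
abscissa and with ordinates different from $1$ and $2$, and use (a). If
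$\delta=1$, then we place them at points $(\beta,0)$ and use (b). In
both cases we obtain a $TD(k,s^2t+v;u,s^2,s^2)$, and
$s^2t+v=s^2(t-\delta)+u$. Since $u\ge k$ is a prime, the hole of order
$u$ can be filled.
\end{proof}

\begin{proposition}\label{proout}
Suppose that the numbers $M+w+w'$ are $s$-good for all
$w,w'\in\{0,1,s,s^2\}$. Let $r\ge6s$ be a prime. Then there is a
$TD(k,Mr+v)$ for every integer $v$ with $0\le v\le rs^2/2$.
\end{proposition}
\begin{proof}
Write $v=x+ys+zs^2$ with $0\le x,y<s$ and $0\le z\le r/2$. So $v$ is a
sum of at most $r/2+2s\le r-k$ weights from $\{1,s,s^2\}$. Place them
at distinct points $(\beta,\beta^2)\in GF(r)^2$. A line passes through
at most two of these points, so every line has an ingredient.
Proposition \ref{proW}(a) gives a design of order $Mr+v$ whose holes
have orders $1$, $s$ or $s^2$. All of them can be filled.
\end{proof}

\section{Prime numbers}

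Let $X$ be a large real number. From now on we put
\[
L=\ln X,\qquad H=L^{11/4},\qquad k=\Bigl\lfloor\frac{X}{50H}\Bigr\rfloor,
\qquad z=\tfrac12\ln L,\qquad W=\prod_{p\le z}p .
\]
The letter $p$ denotes a prime. By the prime number theorem,
$W=L^{1/2+o(1)}$. All estimates are for $X\to\infty$, and they are
uniform in the other variables. Let $\vartheta(u)=\ln u$ if $u$ is a
prime and $\vartheta(u)=0$ otherwise. We write $e(\alpha)=e^{2\pi
i\alpha}$. As usual, $\varphi$ is the Euler function, $\mu$ is the
M\"obius function, and $c_q(u)=\sum_{a\bmod q,\ (a,q)=1}e(au/q)$ is the
Ramanujan sum.

We need four known estimates. The first two are due to Siegel and
Walfisz and to Vinogradov \cite[Chapters 22, 25]{Dav}. The third one
follows from the first when $|\xi|$ is at most a power of $L$, and from
the Vinogradov--Korobov zero-free region for larger $|\xi|$; see
\cite[Section 2]{MRT}. The last one is the mean value theorem
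\cite{MV}.

\begin{proposition}\label{proknown}
Let $A>0$ be fixed, $(a,q)=1$ and $X\le Z\le X^3$.

\noindent{\rm (a)} If $q\le L^A$ and $0\le y\le Z$, then
$\sum_{u\le y,\ u\equiv a\,(q)}\vartheta(u)=y/\varphi(q)+O(ZL^{-A})$.

\noindent{\rm (b)} If $|\alpha-a/q|\le q^{-2}$, then
\[
\sum_{u\le Z}\vartheta(u)e(u\alpha)\ll
\bigl(Zq^{-1/2}+Z^{4/5}+(Zq)^{1/2}\bigr)L^4 .
\]
{\rm (c)} If $q\le L$ and $\xi$ is real with $|\xi|\le X^2$, then
\[
\sum_{X<u\le2X,\ u\equiv a\,(q)}\vartheta(u)u^{-i\xi}
=\frac1{\varphi(q)}\int_X^{2X}y^{-i\xi}\,dy+O(XL^{-A}).
\]
{\rm (d)} If real numbers $\lambda_1,\dots,\lambda_J$ differ pairwise
by at least $\eta>0$, then the integral of $|\sum_j
e^{i\lambda_j\xi}|^2$ over any interval of length $X$ is
$O((X+1/\eta)J)$.
\end{proposition}

For a positive multiple $d$ of $W$ put
\[
\mathfrak S(d)=\frac W{\varphi(W)}\prod_{p>z}\Bigl(1+\frac{c_p(d)}{(p-1)^2}\Bigr).
\]
We call a prime $s\in(X,2X]$ {\it regular} if
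\begin{equation}\label{eqreg}
\Bigl|\sum_{u\le y,\ u\equiv c\,(W)}\vartheta(u)\vartheta(u+hs^2)
-\mathfrak S(hs^2)\frac y{\varphi(W)}\Bigr|\le\frac{X^2}L
\end{equation}
for all $y\in[0,9HX^2]$, all $c$ coprime to $W$, and all positive
multiples $h\le H$ of $W$. Such an $h$ has at most $\ln H/\ln z$ prime
factors greater than $z$, so the sum of their reciprocals is $O(1/\ln
z)$. Therefore
\begin{equation}\label{eqS}
\mathfrak S(hs^2)=(1+o(1))\,W/\varphi(W).
\end{equation}

The next proposition is of the same type as the theorem of Perelli
\cite{Perelli} on Goldbach numbers among the values of a polynomial. We
give a proof, since we need uniformity in $y$, $c$ and $h$.

\begin{proposition}\label{proreg}
All but $O(XL^{-9})$ primes in $(X,2X]$ are regular.
\end{proposition}
\begin{proof}
Put $Y=13HX^2$ and $Q=L^{120}$. We use the approximation (see
\cite{HB})
\[
\Lambda_Q(u)=\sum_{q\le Q}\frac{\mu(q)}{\varphi(q)}c_q(u).
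\]
Let $\Delta=\vartheta-\Lambda_Q$ on $[1,Y]$ and $\Delta=0$ elsewhere.
For a finitely supported function $f$ write $\widehat
f(\alpha)=\sum_uf(u)e(u\alpha)$. Norms are taken over $\alpha\in[0,1]$.

{\it Step 1: estimates for $\Delta$.} Put $D(\beta)=\sum_{1\le u\le
Y}e(u\beta)$. Then
\[
\sum_{1\le u\le Y}\Lambda_Q(u)e(u\alpha)=\sum_{q'\le Q}
\frac{\mu(q')}{\varphi(q')}\sum_{a'\bmod q',\ (a',q')=1}D(\alpha-a'/q').
\]
By Dirichlet's theorem there is a reduced fraction $a/q$ with $q\le
Y/Q^3$ and $|\alpha-a/q|\le Q^3/(qY)$. Every other fraction $a'/q'$
with $q'\le Q$ is at distance at least $1/(2qQ)\ge Q^2/(2Y)$ from
$\alpha$ modulo $1$. So these fractions contribute $O(Y/Q)$ in total.
If $q\le Q$, then by Proposition \ref{proknown}(a) and partial
summation the term of $a/q$ equals $\sum_{u\le
Y}\vartheta(u)e(u\alpha)+O(Y/Q)$. If $q>Q$, then there is no such term,
and the sum over primes is $O(YL^4Q^{-1/2})$ by Proposition
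\ref{proknown}(b). Hence $\|\widehat\Delta\|_\infty\ll YL^4Q^{-1/2}$.

By the orthogonality of Ramanujan sums, $\sum_{1\le u\le
Y}\Lambda_Q(u)^2\ll YL$. So $\|\widehat\Delta\|_2^2\ll YL^2$, and
\[
\|\widehat\Delta\|_4\le\|\widehat\Delta\|_\infty^{1/2}\|\widehat\Delta\|_2^{1/2}
\ll Y^{3/4}L^{5/2}Q^{-1/4}.
\]

{\it Step 2: the main term.} Fix $y,c,h$ as in (\ref{eqreg}). Let
$f(u)=\vartheta(u)$ if $u\le y$ and $u\equiv c\pmod W$, and $f(u)=0$
otherwise. Put $d=hs^2$. Applying Proposition \ref{proknown}(a) to the
moduli ${\rm lcm}(q,W)$, $q\le Q$, we obtain
\[
\sum_uf(u)\Lambda_Q(u+d)=\frac y{\varphi(W)}\sum_{q\le Q}g(q)+O(X^2L^{-2}).
\]
Here $g$ is multiplicative and supported on squarefree integers. For
$p\le z$ we have $c_p(c+d)=-1$, so $g(p)=1/(p-1)$. For $p>z$ the mean
of $c_p(u+d)$ over $u\not\equiv0\pmod p$ is $-c_p(d)/(p-1)$, so
$g(p)=c_p(d)/(p-1)^2$. Thus $\sum_qg(q)=\mathfrak S(d)$. A prime
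divisor $p$ of $d$ satisfies $1+\sqrt p\,|g(p)|<3$, and the other
primes satisfy $|g(p)|=(p-1)^{-2}$. Therefore
\[
\sum_{q>Q}|g(q)|\le Q^{-1/2}\prod_p\bigl(1+\sqrt p\,|g(p)|\bigr)\ll Q^{-1/2}H^2 .
\]
It follows that $\sum_uf(u)\Lambda_Q(u+d)=\mathfrak
S(d)y/\varphi(W)+O(X^2L^{-2})$.

{\it Step 3: the error term.} Note that $y+d\le Y$. Let
$\varepsilon_s=\pm1$ be the sign of $\sum_uf(u)\Delta(u+hs^2)$, and put
$K(\alpha)=\sum_{X<s\le2X}\varepsilon_se(hs^2\alpha)$. The equation
$s_1^2+s_2^2=s_3^2+s_4^2$ has $O(X^2L)$ solutions in positive integers
not exceeding $2X$. So $\|K\|_4\ll X^{1/2}L^{1/4}$. By H\"older's
inequality,
\[
\sum_{X<s\le2X}\Bigl|\sum_uf(u)\Delta(u+hs^2)\Bigr|
=\int_0^1\widehat f\,K\,\overline{\widehat\Delta}\,d\alpha
\le\|\widehat f\|_2\|K\|_4\|\widehat\Delta\|_4\ll X^3L^8Q^{-1/4}.
\]
Hence, for the given $y,c,h$, the left side of (\ref{eqreg}) is
$O(X^2L^{-2})$ for all but $O(XL^{-20})$ primes $s$.

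We apply this to the $O(L^{11})$ triples $(y,c,h)$ in which $y$ is a
multiple of $X^2L^{-4}$ and $c$ is taken modulo $W$. Rounding $y$ down
to such a multiple changes both terms in (\ref{eqreg}) by
$O(X^2L^{-2})$. This completes the proof.
\end{proof}

The following proposition allows us to choose $s$ so that a product
$s^2\tau$ is very close to one of several prescribed numbers.

\begin{proposition}\label{promult}
Let $\mathcal A\subset[2X^3,3X^3]$ be a set of real numbers which
differ pairwise by at least $X^2/5$. Let $\mathcal B\subset[X,1.1X]$ be
a set of integers. Suppose that $|\mathcal A|,|\mathcal B|\ge XL^{-2}$.
Then there are $x\in\mathcal A$, $\tau\in\mathcal B$ and a regular
prime $s\equiv1\pmod W$ such that $|x-s^2\tau|\le6X^2$.
\end{proposition}
\begin{proof}
Fix a smooth function $\psi\ge0$ with support in $[-1,1]$ and integral
$1$, and put $\Psi(\xi)=\int\psi(v)e^{-i\xi v}dv$. Consider
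\[
\Sigma=\sum_{x\in\mathcal A}\ \sum_{\tau\in\mathcal B}\
\sum_{X<s\le2X,\ s\equiv1\,(W)}\vartheta(s)\,
\psi\Bigl(X\ln\frac x{s^2\tau}\Bigr).
\]
Let $\Sigma_0$ be the same expression with the weighted sum over $s$
replaced by $\varphi(W)^{-1}\int_X^{2X}\dots\,ds$. We have
$1.3X<\sqrt{x/\tau}<1.8X$. So the substitution $v=X\ln(x/(s^2\tau))$
shows that each integral is at least $1/2$. Hence
\[
\Sigma_0\ge\frac{|\mathcal A||\mathcal B|}{2\varphi(W)}\ge X^2L^{-5}.
\]
Put $A(\xi)=\sum_xx^{i\xi}$ and $B(\xi)=\sum_\tau\tau^{-i\xi}$. By
Fourier inversion,
\[
\Sigma-\Sigma_0=\frac1{2\pi X}\int_{-\infty}^{\infty}
\Psi(\xi/X)A(\xi)B(\xi)\,\mathcal E(2\xi)\,d\xi,
\]
where $\mathcal E(\xi)$ is the difference between the sum and the main
term in Proposition \ref{proknown}(c) for $q=W$ and $a=1$.

Both sets have $O(X)$ elements and $\Psi$ decays faster than any power.
So the range $|\xi|>X^{3/2}$ contributes $O(1)$. In the remaining range
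$\mathcal E(2\xi)\ll XL^{-10}$. The logarithms of the elements of
$\mathcal A$, and those of $\mathcal B$, differ pairwise by at least
$1/(15X)$. By Proposition \ref{proknown}(d) and the Cauchy--Schwarz
inequality, the integral of $|AB|$ over any interval of length $X$ is
$O(X^2)$. Therefore $\Sigma-\Sigma_0\ll X^2L^{-10}$, and $\Sigma\gg
X^2L^{-5}$.

For given $s$ and $\tau$ only $O(1)$ elements $x$ give a nonzero term.
So one prime $s$ contributes $O(XL)$ to $\Sigma$, and the number of
contributing primes is $\gg XL^{-6}$. By Proposition \ref{proreg}, one
of them is regular. For a nonzero term we have
$|\ln(x/(s^2\tau))|\le1/X$, whence $|x-s^2\tau|\le6X^2$.
\end{proof}

\section{Lower bounds for the number of MOLS}

Let $a$ be coprime to $W$. An integer $\tau\in[X,1.1X]$ is called {\it
$a$-rich} if the interval $[\tau-2H,\tau-H]$ contains at least $L$
primes congruent to $a$ modulo $W$.

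\begin{proposition}\label{prorich}
There are at least $XL^{-2}$ integers that are $a$-rich.
\end{proposition}
\begin{proof}
By Proposition \ref{proknown}(a), the mean number of such primes over
all $\tau$ is $(1+o(1))H/(\varphi(W)L)\ge3L$. For each $\tau$ this
number is at most $H+1$. So the proportion of $a$-rich integers is at
least $2L/(H+1)\ge L^{-7/4}$.
\end{proof}

\begin{proposition}\label{provar}
Let $s\equiv1\pmod W$ be a regular prime and let $\tau$ be $a$-rich.
Let $b$ be an integer such that $b-a+\delta$ is coprime to $W$ for some
$\delta\in\{0,1\}$. Then all but $o(X^2/W)$ integers $m$ with
\begin{equation}\label{eqm}
m\equiv b\pmod W,\qquad |m-s^2\tau|\le10s^2
\end{equation}
are $s$-good.
\end{proposition}
\begin{proof}
Choose a set $T$ of $\ell=\lceil L\rceil$ primes from
$[\tau-2H,\tau-H]$ that are congruent to $a$ modulo $W$. For $t\in T$
and $m$ as in (\ref{eqm}) put $u=m-s^2(t-\delta)$. Then $u\equiv
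b-a+\delta\pmod W$ and
\[
2s^2\le(H-10)s^2\le u\le(2H+11)s^2\le\min\{9HX^2,\ s^2t/(8k)\}.
\]
By Proposition \ref{proin}, $m$ is $s$-good whenever the number
\[
R(m)=\sum_{t\in T}\vartheta\bigl(m-s^2(t-\delta)\bigr)
\]
is positive. Put $J=20s^2/W$ and $\rho=W/\varphi(W)$. There are
$J+O(1)$ integers $m$ in (\ref{eqm}), and $\rho\to\infty$. By
Proposition \ref{proknown}(a),
\[
\sum_mR(m)=(1+o(1))\,\ell\rho J .
\]

Now expand $\sum_mR(m)^2$. For two primes $t>t'$ from $T$, the
difference $h=t-t'\le H$ is a multiple of $W$. The corresponding term
is the sum of $\vartheta(u)\vartheta(u+hs^2)$ over $u\equiv
b-a+\delta\pmod W$ in an interval of length $20s^2$. By (\ref{eqreg}),
(\ref{eqS}) and the relation $W=o(L)$, it equals $(1+o(1))\rho^2J$. The
terms with $t=t'$ contribute $O(L\ell\rho J)=o(\ell^2\rho^2J)$ in
total. Hence
\[
\sum_m\bigl(R(m)-\ell\rho\bigr)^2=o(\ell^2\rho^2J),
\]
and $R(m)=0$ for only $o(J)$ integers $m$.
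\end{proof}

\begin{theorem}\label{thall}
For all sufficiently large $n$ we have $N(n)\ge n^{1/4}/\ln^3n$.
\end{theorem}
\begin{proof}
Put $X=(n/36)^{1/4}$. Let $\mathcal A$ be the set of numbers $n/r$,
where $r\in[12X,18X]$ is a prime. These numbers lie in $[2X^3,3X^3]$
and differ pairwise by at least $2n/(18X)^2>X^2/5$. There are more than
$X/L$ of them. Let $\mathcal B$ be the set of $1$-rich integers. By
Propositions \ref{prorich} and \ref{promult}, there are a prime
$r\in[12X,18X]$, a $1$-rich $\tau$ and a regular prime $s\equiv1\pmod
W$ such that
\[
|n/r-s^2\tau|\le6X^2 .
\]

Consider the multiples $M$ of $W$ in the interval $[n/r-s^2/2,\,n/r]$.
There are at least $X^2/(3W)$ of them. For $w,w'\in\{0,1,s,s^2\}$ the
number $m=M+w+w'$ satisfies $|m-s^2\tau|\le10s^2$. It is congruent
modulo $W$ to some $b\in\{0,1,2\}$. Take $\delta=1$ for $b=1$ and
$\delta=0$ otherwise. Then $b-1+\delta=\pm1$, so Proposition
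\ref{provar} applies with $a=1$. Thus, for each of the sixteen pairs
$(w,w')$, the number $M+w+w'$ fails to be $s$-good for only $o(X^2/W)$
values of $M$.

Choose $M$ for which all these numbers are $s$-good. Then $n=Mr+v$ with
$0\le v\le rs^2/2$, and $r\ge6s$. By Proposition \ref{proout} there is
a $TD(k,n)$. Hence
\[
N(n)\ge k-2\gg n^{1/4}(\ln n)^{-11/4},
\]
which implies the statement.
\end{proof}

In other words, $t$ MOLS of order $n$ exist for all $t\ge2$ and all
$n\ge Ct^4\ln^{12}t$, where $C$ is an absolute constant. This constant
is not effective, because of Proposition \ref{proknown}(a).

\begin{theorem}\label{thae}
The inequality $N(n)\ge n^{1/3}/\ln^3n$ holds for all $n$ outside a set
of natural density zero.
\end{theorem}
\begin{proof}
For $m\in[2X^3,3X^3]$ and large $X$ we have $k-2\ge m^{1/3}/\ln^3m$. So
it suffices to show that a $TD(k,m)$ exists for all but $o(X^3)$
integers $m$ in this interval.

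Fix $\varepsilon>0$ and a residue $b$ modulo $W$. Choose
$\delta\in\{0,1\}$ so that $b+\delta$ is even. By the Chinese remainder
theorem there is an $a$ such that both $a$ and $b-a+\delta$ are coprime
to $W$. Cover $[2X^3,3X^3]$ by the intervals $[x,x+X^2)$, where
$x=2X^3+jX^2$ and $j$ is an integer with $0\le j\le X$. Call an
interval {\it bad} if it contains more than $\varepsilon X^2/W$
integers $m\equiv b\pmod W$ for which there is no $TD(k,m)$.

Suppose that there are at least $XL^{-2}$ bad intervals. Apply
Proposition \ref{promult} to their left ends and to the $a$-rich
integers. We obtain a regular prime $s\equiv1\pmod W$, an $a$-rich
$\tau$, and a bad interval on which $|m-s^2\tau|\le7X^2\le10s^2$. For
large $X$ this contradicts Proposition \ref{provar}.

So for each $b$ there are fewer than $XL^{-2}$ bad intervals. Summing
over $b$, we find that the number of exceptional $m$ is at most
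\[
(X+1)\,\varepsilon X^2+W\cdot XL^{-2}\,(X^2/W+1)\le2\varepsilon X^3 .
\]
Since $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
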